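\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\gk}{\mathfrak{k}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}

\begin{document}

\begin{center}
\textbf{\Large The tangent sheaf of the moduli space of principal bundles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent\textbf{Abstract.}
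Let $G$ be a simple complex algebraic group, classical or exceptional, and let $C$ be any smooth projective curve of genus at least $3$. We prove that the tangent sheaf of each component of the moduli space of semistable $G$-bundles on $C$ is stable. We also prove that all its Schur powers are stable, except possibly in type $A_1$ and genus $3$.

\smallskip
\noindent\textbf{Keywords.} Principal bundles, moduli spaces, Hecke curves, stability.

\noindent\textbf{Mathematics Subject Classification.} 14H60, 14D20, 14J45.

\section{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g$, and let $G$ be a connected complex algebraic group with simple Lie algebra $\g$. The letter $M$ stands for one of the following varieties:
\begin{itemize}
\item a connected component of the moduli space of semistable $G$-bundles on $C$;
\item for $G$ simply connected, the moduli space of semistable $\widehat G$-bundles with fixed determinant, where $\widehat G$ is a reductive extension of $\mathbb{G}_m$ by $G$.
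\end{itemize}
The second case includes the spaces $SU_C(r,d)$ of vector bundles of rank $r$ with fixed determinant of degree $d$. In both cases $M$ is a Fano variety of Picard number one, usually singular. We ask whether its tangent sheaf $T_M$ is slope stable.

Stability was long conjectured for all Fano manifolds of Picard number one, but Kanemitsu \cite{Kan} found counterexamples. Hwang \cite{Hw2} proved it for $SU_C(2,1)$, and a preprint of Iyer \cite{Iy} treats $SU_C(r,d)$ with $r$ and $d$ coprime. For symplectic and orthogonal bundles, Choe, Hitching and Hong \cite{CHH} proved, under bounds on the genus, the weaker statement that the tangent bundle is simple. We know of no earlier result for the exceptional groups.

Using the rational curves attached to the $SL_2$ of the highest root, we answer the question for all groups and all topological types.

\begin{theoremalph}\label{A}
If $g\geq 3$, the sheaf $T_M$ is stable. The same holds if $g=2$ and $M=SU_C(r,d)$ with $r$ and $d$ coprime.
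\end{theoremalph}

For a partition $\lambda$ with at most $\dim M$ rows, let $S_\lambda T_M$ be the reflexive hull of the corresponding Schur power. By studying the reductions of the structure group of $T_M$, we obtain a stronger statement.

\begin{theoremalph}\label{B}
Assume that $g\geq 4$, or that $g=3$ and $\g\neq\mathfrak{sl}_2$. Then every $S_\lambda T_M$ is stable. In particular, the sheaves of reflexive $p$-forms, for $p\leq\dim M$, and the reflexive symmetric powers of $T_M$ are stable.
\end{theoremalph}

We do not treat the remaining spaces in genus $2$.

Hecke curves go back to Narasimhan and Ramanan \cite{NR}; for classical groups see also \cite{HR,CCL}. Testing a subsheaf against the tangent spaces of the variety of tangent directions of such curves is Hwang's method \cite{Hw1,Hw2}. Our use of a splitting type to restrict a structure group follows Hwang and Mok \cite{HM}, and Theorem \ref{B} can be read as a computation of the holonomy group of Balaji and Koll\'ar \cite{BK}. Two ingredients make the proofs uniform in $G$: a vanishing theorem for the general adjoint bundle (Proposition \ref{vanishing}) and an inequality for the tangent spaces of the minimal nilpotent orbit (Lemma \ref{orbit}).

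\begin{nota}\
\begin{itemize}
\item $D=\dim\g$ and $n=(g-1)D=\dim M$;
\item $h\geq2$ is the dual Coxeter number of $\g$, and $\langle\ ,\ \rangle$ is the Killing form;
\item $\cN\subset\g$ is the minimal nilpotent orbit. It is irreducible of dimension $2h-2$, it spans $\g$, and its tangent space at $N$ is $[\g,N]$;
\item $\ad P$ is the vector bundle with fibre $\g$ associated with a principal bundle $P$;
\item $K_C$ is the canonical bundle of $C$;
\item an open subset is \emph{big} if its complement has codimension at least $2$.
\end{itemize}
\end{nota}

\section{A vanishing theorem for the general adjoint bundle}

\subsection{The moduli spaces}
Let $\cM$ be the stack of all bundles, semistable or not, of the type parametrized by $M$. It is smooth and irreducible. Let $\cM^\circ\subset\cM$ and $M^\circ\subset M$ be the loci of stable bundles all of whose automorphisms are central. We use the following known facts for $g\geq 3$.

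\begin{enumerate}
\item[(F1)] The variety $M$ is normal and projective, $M^\circ$ is smooth, and both $M^\circ\subset M$ and $\cM^\circ\subset\cM$ are big. The map $\cM^\circ\to M^\circ$ is a gerbe with finite band. For $P\in M^\circ$ one has $H^0(\ad P)=0$ and $T_PM=H^1(\ad P)$. See \cite{Ram,Fal,BH2,BH3}.
\item[(F2)] The group $\mathrm{Pic}(\cM)$ has rank one \cite{BLS,BH1}. Hence so does $\mathrm{Cl}(M)=\mathrm{Pic}(M^\circ)$.
\end{enumerate}

Both facts also hold for $g=2$ and $M=SU_C(r,d)$ with $r,d$ coprime. In that case $M=M^\circ$, and the anticanonical class is twice the generator of $\mathrm{Pic}(M)\simeq\mathbb{Z}$ \cite{DN}.

By Serre duality, $T_P^*M=H^0(\ad P\otimes K_C)$ for $P\in M^\circ$.

\subsection{Principal bundles with abelian holonomy}

\begin{lem}\label{abelian}
Let $g\geq2$. Every topological type of $G_{\mathrm{ad}}$-bundles on $C$ contains a flat bundle $P_0$ such that
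$$\ad P_0=(\s\otimes\cO_C)\oplus\bigoplus_j L_j .$$
Here $\s\subset\g$ is the Lie algebra of a torus, the elements of $\s$ define flat sections, and the $L_j$ are non-trivial line bundles of degree $0$.
\end{lem}

\begin{proof}
Let $G_c$ be a compact form of $G_{\mathrm{ad}}$. Topological types correspond to central elements of the universal cover of $G_c$. Every element of a connected compact semisimple group is a commutator \cite{Go}. So there are commuting elements $a,b\in G_c$ whose lifts have the prescribed central commutator.

Let $S_c$ be a maximal torus of the centralizer of $\{a,b\}$ in $G_c$, let $c$ be a topological generator of $S_c$, and let $\s$ be its complexified Lie algebra. Send the standard generators $a_1,b_1,a_2$ of $\pi_1(C)$ to $a,b,c$, and the other generators to $1$. The resulting flat bundle has the prescribed type.

Its holonomy is abelian and unitary, so $\g$ splits into unitary characters. The invariant part is the centralizer of $S_c$ in the Lie algebra $\g^{a,b}$, that is $\s$. A non-trivial unitary character of $\pi_1(C)$ defines a non-trivial line bundle of degree $0$.
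\end{proof}

\subsection{Deformation away from the torus}

\begin{prop}\label{vanishing}
Let $g\geq 2$. There is a reduced effective divisor $\Delta$ of degree $g-1$ such that a general $P\in\cM$ satisfies
\begin{equation}\label{star}
H^0(C,\ad P\otimes K_C(-\Delta))=0 .
\end{equation}
\end{prop}

\begin{proof}
The bundle $\ad P(\Delta)$ has Euler characteristic $0$. By Serre duality, \eqref{star} is therefore equivalent to $H^0(\ad P(\Delta))=0$, which is an open condition. The map from $\cM$ to the stack of $G_{\mathrm{ad}}$-bundles is smooth, and the bundles of a given topological type form an irreducible stack. So it is enough to find one $G_{\mathrm{ad}}$-bundle of each type with this vanishing.

Take $P_0$ as in Lemma \ref{abelian}, take $\Delta$ general, and let $y\in\Delta$. As $h^0(K_C\otimes L_j^{-1})=g-1$, we have $H^0(L_j(\Delta))=0$ for all $j$. Moreover $h^0(\cO_C(\Delta))=1$, and a generator $\omega$ of $H^0(K_C(-\Delta))$ has a simple zero at $y$. In particular
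\begin{equation}\label{sections}
H^0(\ad P_0(\Delta))=\s .
\end{equation}

Choose a Cartan subalgebra containing $\s$, and root vectors with $\langle e_\alpha,e_{-\alpha}\rangle=1$. Put $X=\sum_\alpha e_\alpha$, summed over all roots. For $s,s'\in\s$,
\begin{equation}\label{killing}
\langle [X,[X,s]],s'\rangle=\sum_\alpha\alpha(s)\alpha(s')=\langle s,s'\rangle .
\end{equation}
This form is non-degenerate on $\s$, because $\s$ is the Lie algebra of a torus.

Fix a coordinate $z$ on a small disc centred at $y$, and a flat trivialization of $P_0$ on it. Regluing $P_0$ along the punctured disc by $\exp(tX/z)$ gives a holomorphic family $(P_t)_{t\in\C}$. A section of $\ad P_t(\Delta)$ is a holomorphic section $\sigma$ of $\ad P_0(\Delta)$ on $C\setminus\{y\}$ such that $\exp(-t\ad X/z)\,\sigma$ has at most a simple pole at $y$.

Suppose that $H^0(\ad P_t(\Delta))\neq0$ for all $t$. The direct image on the $t$-line then has positive rank. Taking a local section and dividing it by a power of $t$, we get a family of sections
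$$\sigma_0+t\sigma_1+t^2\sigma_2+\cdots,\qquad \sigma_0\neq0 .$$
The following three expressions have at most a simple pole at $y$:
$$\sigma_0,\qquad \sigma_1-\frac{[X,\sigma_0]}{z},\qquad
\sigma_2-\frac{[X,\sigma_1]}{z}+\frac{[X,[X,\sigma_0]]}{2z^2}.$$
By \eqref{sections}, the first condition gives $\sigma_0=s\in\s$. The second then gives $\sigma_1\in\s$. By the third, $\sigma_2$ has a pole of order at most $2$ at $y$, and its coefficient of $z^{-2}$ is $-\frac12[X,[X,s]]$.

For $s'\in\s$, the form $\langle\sigma_2,s'\rangle\,\omega$ is holomorphic outside $y$, so its residue at $y$ vanishes. By \eqref{killing}, this residue is a non-zero multiple of $\langle s,s'\rangle$. Hence $s=0$, a contradiction.
\end{proof}

\section{Hecke curves arising from the highest root}

Let $(e,\theta^\vee,f)$ be an $\mathfrak{sl}_2$-triple for the highest root $\theta$, so that $e\in\cN$. The triple $(z^{-1}e,\theta^\vee,zf)$ defines a homomorphism $SL_2\to G(\C((z)))$. The Borel subgroup $B\subset SL_2$ corresponding to $\theta^\vee$ and $zf$ maps into $G(\C[[z]])$.

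Take $P\in\cM$, a point $x\in C$, a coordinate $z$ at $x$ and a trivialization of $P$ on the formal disc. Regluing $P$ by $s\in SL_2$ gives a family of bundles $P_s$, and thus a morphism
$$\varphi:\PP^1=SL_2/B\longrightarrow\cM .$$
We call $\varphi$ a \emph{Hecke curve}. It sends the base point $o$ to $P$.

The trivialization identifies $e$ with a minimal nilpotent element $N\in(\ad P)_x$. Consider the space of principal parts
$$A_{x,N}=z^{-1}[\g,N]\oplus\C z^{-2}N .$$
It has dimension $2h-1$ and does not depend on the coordinate or on the trivialization. The coboundary map sends it to $H^1(\ad P)$. Equivalently, it is paired with $H^0(\ad P\otimes K_C)$ by the residue at $x$.

To speak of a general Hecke curve, let $x$ vary in an open subset $U\subset C$ carrying an \'etale function $u$, and take $z=u-u(x)$. For $m$ large, $\varphi$ depends only on the trivialization modulo $z^m$. The bundles $P$, points $x\in U$ and trivializations modulo $z^m$ form a smooth irreducible stack $\cY$. It dominates the stack of triples $(P,x,N)$.

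\begin{lem}\label{avoid}
A general Hecke curve lies in any given big open substack of $\cM$.
\end{lem}

\begin{proof}
For fixed $s$, the map $\cY\to\cM$ given by $P_s$ is smooth. Indeed, the inclusion $\ad P(-mx)\subset\ad P_s$ has torsion cokernel, so it induces a surjection on $H^1$. Thus $\cY\times\PP^1\to\cM$ is smooth. The preimage of a closed substack of codimension at least $2$ has codimension at least $2$, so its projection to $\cY$ is a proper closed substack.
\end{proof}

By (F1), a general Hecke curve therefore defines a morphism to any given big open subset of $M^\circ$. We still denote it by $\varphi$.

\begin{lem}\label{sequence}
Let $\varphi:\PP^1\to M^\circ$ be a Hecke curve. There are vector spaces $E^0,E^1$ and an exact sequence
$$0\to E^0\otimes\cO\to\cA\to\varphi^*T_M\to E^1\otimes\cO\to0,
\qquad \cA=\cO(2)\oplus\cO(1)^{2h-2}.$$
At $o$, the middle map is $A_{x,N}\to H^1(\ad P)$, and the fibre of $\cO(2)$ is spanned by $z^{-1}N$. In particular $\varphi^*T_M$ is nef of degree $2h$.
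\end{lem}

\begin{proof}
Put $\Lambda_s=\mathrm{Ad}(s)\g[[z]]$ and
$$\Lambda=\g[[z]]+z^{-1}[\g,e]+\C z^{-2}e .$$
By Appendix \ref{app}, the $\C[[z]]$-lattice $\Lambda$ contains every $\Lambda_s$, and the quotients $\Lambda/\Lambda_s$ form a bundle $\cA$ of the stated type.

Let $E$ be the vector bundle on $C$ which equals $\ad P$ outside $x$ and has lattice $\Lambda$ at $x$. It does not depend on $s$, and there are exact sequences
$$0\to\ad P_s\to E\to\Lambda/\Lambda_s\to0 .$$
Since $H^0(\ad P_s)=0$, taking direct images on $\PP^1$ gives the result with $E^i=H^i(C,E)$.
\end{proof}

\section{Inequalities between dimensions}

\begin{lem}\label{orbit}
Let $F\subset\g$ be a subspace of dimension $\rho$. For general $N\in\cN$, the Killing pairing between $F$ and $[\g,N]$ has rank at least $(2h-2)\rho/D$. The inequality is strict if $0<\rho<D$.
\end{lem}

\begin{proof}
For a subspace $U\subset\g$ and $N$ general, put
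$$\psi(U)=\dim\bigl(U\cap[\g,N]\bigr)-\frac{2h-2}{D}\dim U .$$
The rank in question is $(2h-2)\rho/D-\psi(F^\perp)$, and $\psi(0)=\psi(\g)=0$. We must show that $\psi<0$ on all other subspaces.

The function $\psi$ is $G$-invariant and satisfies
$$\psi(U+U')+\psi(U\cap U')\geq\psi(U)+\psi(U').$$
So the subspaces where $\psi$ is maximal form a family closed under sums, intersections and the action of $G$. Its largest member is an ideal of $\g$. Hence the maximum of $\psi$ is $0$.

Suppose that it is attained at a proper non-zero subspace, and let $U$ be a minimal one. A translate of $U$ either lies in a given maximizing subspace or meets it in $0$. Therefore $\g=U_1\oplus\dots\oplus U_k$, where $k\geq2$ and the $U_i$ are translates of $U$. By counting dimensions,
$$[\g,N]=\bigoplus_i\bigl(U_i\cap[\g,N]\bigr)$$
for general $N$. So the projector $\pi$ onto $U_1$ preserves $[\g,N]$ for general $N$, and hence for all $N\in\cN$.

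Since $N\in[\g,N]$, the vector field $N\mapsto\pi N$ is tangent to $\cN$. The tangent space of $\cN$ is constant along each integral curve $\exp(t\pi)N$. But $\PP(\cN)$ is a smooth projective variety which is not a linear space, so its Gauss map is finite \cite{Zak}. Thus every $N\in\cN$ is an eigenvector of $\pi$. As $\cN$ is irreducible and spans $\g$, the projector $\pi$ is a scalar, a contradiction.
\end{proof}

\begin{prop}\label{rank}
Let $P\in M^\circ$ satisfy \eqref{star}, and let $W\subset H^0(\ad P\otimes K_C)$ have dimension $w>0$. For general $(x,N)$, the space $W$ does not annihilate $z^{-1}N$, and the rank $k$ of the pairing $W\times A_{x,N}\to\C$ satisfies:
\begin{enumerate}
\item $k+1>2hw/n$, if $g\geq3$ and $w<n$;
\item $k=2h-1$, if $g\geq3$ and $w=n$;
\item $k>(2h-2)w/n$, if $g=2$ and $w<n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F\subset\ad P$ be the smallest subbundle with $W\subset H^0(F\otimes K_C)$, and let $\rho\leq w$ be its rank. By \eqref{star}, restriction to $\Delta$ is injective on $W$. Hence $w\leq\rho(g-1)$, that is
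\begin{equation}\label{ratio}
\rho/D\geq w/n .
\end{equation}
For general $x$, the evaluation $W\to(F\otimes K_C)_x$ is onto. Since $\cN$ spans $\g$, the space $W$ does not annihilate $z^{-1}N$ for general $N$. By Lemma \ref{orbit}, the rank $k_1$ of the pairing of $W$ with $z^{-1}[\g,N]$ satisfies
$$k_1\geq(2h-2)\rho/D,$$
with strict inequality if $\rho<D$.

\emph{First case: $w>\rho$.} By \eqref{ratio} we have $g\geq3$. Let $W_x\neq0$ be the subspace of sections in $W$ which vanish at $x$. We claim that, for general $x$, one of them has a simple zero at $x$.

Suppose not, and let $\sigma_x\in W_x$ depend holomorphically on $x$. Differentiating $\sigma_x(x)=0$ gives $d\sigma_x/dx\in W_x$. So $W_x$ is locally constant. Its elements then vanish identically, which is absurd.

A section with a simple zero at $x$ annihilates $z^{-1}\g$, and for general $N$ it does not annihilate $z^{-2}N$. Therefore $k=k_1+1$. By \eqref{ratio},
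$$k+1\geq(2h-2)\frac wn+2 .$$
If $w<n$, the right side exceeds $2hw/n$. If $w=n$, we get $k=2h-1$.

\emph{Second case: $w=\rho$.} Now $\rho/D=(g-1)w/n$. If $g\geq3$, then $w<n$ and
$$k\geq k_1\geq(4h-4)w/n\geq2hw/n .$$
If $g=2$ and $w<n$, then $\rho<D$, so $k\geq k_1>(2h-2)w/n$.
\end{proof}

\section{Stability of the tangent sheaf}

\begin{proof}[Proof of Theorem \ref{A}]
By (F2), slopes on $M$ can be computed, up to a positive factor, by degrees on a Hecke curve contained in $M^\circ$. In this normalization $T_M$ has slope $2h/n$, by Lemma \ref{sequence}. Let $\cQ$ be a torsion-free quotient of $T_M$ of rank $w$, with $0<w<n$. We must prove that
\begin{equation}\label{goal}
\deg\cQ>2hw/n .
\end{equation}

Let $\varphi$ be a general Hecke curve, with data $(P,x,N)$. By Lemma \ref{avoid}, it lies in the big open subset of $M^\circ$ where $\cQ$ is locally free. By Proposition \ref{vanishing}, $P$ satisfies \eqref{star}. The conclusions of Proposition \ref{rank} for $W=\cQ_P^*\subset T_P^*M$ are non-empty open conditions on $\cY$, so they hold for $\varphi$.

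The bundle $\varphi^*\cQ$ is a quotient of a nef bundle, so
$$\varphi^*\cQ=\bigoplus_i\cO(a_i),\qquad a_i\geq0 .$$
The composite $\cA\to\varphi^*T_M\to\varphi^*\cQ$ takes values in the sum of the factors with $a_i\geq1$, and it has rank $k$ at $o$. So at least $k$ of the $a_i$ are positive. Its restriction to $\cO(2)$ is non-zero, because $W$ does not annihilate $z^{-1}N$. So some $a_i$ is at least $2$. Hence
$$\deg\cQ\geq k+1 .$$
For $g\geq3$, this gives \eqref{goal} by Proposition \ref{rank}(1).

Now let $g=2$ and $M=SU_C(r,d)$ with $r,d$ coprime. The generator of $\mathrm{Pic}(M)$ has degree $h$ on $\varphi$, so $\deg\cQ$ is a positive multiple of $h$. If $\deg\cQ\geq2h$, then \eqref{goal} is clear. If $\deg\cQ=h$, Proposition \ref{rank}(3) gives $h-1>(2h-2)w/n$. Then $w<n/2$, which is \eqref{goal}.
\end{proof}

\section{Reductions of the structure group and stability of Schur powers}

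In this section we work under the hypotheses of Theorem \ref{B}. We use the following classical theorem \cite{GQS}: an irreducible complex Lie subalgebra of $\mathfrak{gl}(V)$ containing an element of rank one is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, possibly with the scalars added.

\begin{prop}\label{structure}
Let $K\subset GL_n$ be an algebraic subgroup which contains the scalars and acts irreducibly on $\C^n$. If the structure group of $T_M$ reduces to $K$ on a big open subset $M'\subset M^\circ$, then $K=GL_n$.
\end{prop}

\begin{proof}
The group $K$ is reductive, since it acts faithfully and irreducibly. Fix a general $P\in M'$, put $V=T_PM$, and view $K$ as a subgroup of $GL(V)$. Let $\mathcal{C}\subset V$ be the set of classes $v_{x,N}$ of the principal parts $z^{-1}N$, for all $(x,N)$. It is irreducible. It spans $V$, because a section of $\ad P\otimes K_C$ which annihilates it vanishes at every point.

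The differential of $(x,N)\mapsto v_{x,N}$ has the same image as $A_{x,N}\to V$. By Proposition \ref{rank}(2), the latter map is injective for general $(x,N)$. So $\dim\mathcal{C}=2h-1$.

\begin{enumerate}
\item \emph{A cocharacter of $K$.}
For general $(x,N)$, take a corresponding Hecke curve $\varphi$ in $M'$. In Lemma \ref{sequence} we have $E^0=0$, by the injectivity just noted. Hence
$$\varphi^*T_M=\cO(2)\oplus\cO(1)^{2h-2}\oplus\cO^{\,n-2h+1}.$$
A $K$-bundle on $\PP^1$ reduces to the identity component $K^0$. By Grothendieck's theorem \cite{Gr}, it comes from a cocharacter of $K^0$. This cocharacter defines a grading
$$V=V_2\oplus V_1\oplus V_0,\qquad V_2=\C v_{x,N},\quad\dim V_1=2h-2,$$
and a grading $\gk=\bigoplus_{|j|\leq2}\gk_j$ of the Lie algebra of $K$.

\item \emph{The group $K^0$ is irreducible.}
The weight $2$ has multiplicity one. So $v_{x,N}$ lies in a single isotypic component of the $K^0$-module $V$, and this component is irreducible. There are finitely many isotypic components, while $\mathcal{C}$ is irreducible and spans $V$. Thus $V$ is an irreducible $K^0$-module.

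\item \emph{The space $\gk_2$ is not zero.}
Suppose that $\gk_2=0$ for a dense set of pairs $(x,N)$. Then $\gk_{-2}=0$ for these pairs, as $\gk$ is reductive. Write $v=v_{x,N}$. The line $\C v$ is preserved by $\gk_0\oplus\gk_1$, so irreducibility gives
\begin{equation}\label{osc}
V=\C v+\gk_{-1}v+\gk_{-1}\gk_{-1}v .
\end{equation}
Also $\gk v\subset V_2\oplus V_1$, so the orbit $K^0v$ has dimension at most $2h-1$.

By (1), every general vector of $\mathcal{C}$ spans a line preserved by a parabolic subgroup of $K^0$. So these vectors all lie in the orbit of highest weight vectors, which is $K^0v$. By dimension, they are dense in this orbit.

Now \eqref{osc} says that the second osculating space of the orbit is $V$. At a general point, this space is spanned by the derivatives of order at most $2$ of the parametrization $(x,N)\mapsto v_{x,N}$. These derivatives lie in the image of
$$z^{-1}\g+z^{-2}[\g,N]+\C z^{-3}N .$$
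Therefore $n\leq D+2h-1$, that is $(g-2)D\leq2h-1$. By Appendix \ref{app}, $D\geq2h-1$, with equality only for $\mathfrak{sl}_2$. This contradicts our hypotheses.

\item \emph{Conclusion.}
A non-zero element of $\gk_2$ has image $V_2$, so it has rank one. By \cite{GQS}, $\gk$ is either $\mathfrak{gl}(V)$ or $\mathfrak{sp}(V)\oplus\C$. In the second case the weights of a cocharacter are symmetric about their centre. This forces $\dim V_0=1$, that is $n=2h$, which is impossible because $n\geq2D>2h$. So $K=GL_n$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $\mathcal{S}=S_\lambda T_M$. Let $Y\subset M^\circ$ be a general complete intersection curve of sufficiently large multidegree. By Theorem \ref{A} and the Mehta--Ramanathan restriction theorem (\cite{MR}, and \cite{BK} for normal varieties), the bundle $T_M|_Y$ is stable. By the Enriques--Severi lemma for reflexive sheaves, we may also assume that restriction $\End(\mathcal{S})\to\End(\mathcal{S}|_Y)$ is bijective.

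By Narasimhan and Seshadri \cite{NS}, the projective bundle of $T_M|_Y$ comes from an irreducible projective unitary representation of $\pi_1(Y)$. In particular $\mathcal{S}|_Y$ is polystable. It suffices to show that $\End(\mathcal{S})=\C$: then $\mathcal{S}|_Y$ is stable, and hence so is $\mathcal{S}$.

Let $\tau\in\End(\mathcal{S})$. At each point of $M^\circ$, writing $\tau$ in the frames of the tangent space gives a $GL_n$-orbit in $\End(S_\lambda\C^n)$. The restriction of $\tau$ to $Y$ is a holomorphic section of a unitary flat bundle, so it is parallel. Hence the orbit is constant along $Y$. Moreover, the stabilizer $K$ of a point of this orbit contains the scalars and the lifts of the holonomy, so it acts irreducibly on $\C^n$.

Two general points of $M$ lie on such a curve $Y$. So one orbit occurs at all general points. An orbit is open in its closure, so the set $M'\subset M^\circ$ where this orbit occurs is open. It contains $Y$, which meets every divisor of $M$, so it is big.

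On $M'$, the frames in which $\tau$ takes a fixed value form a reduction of $T_M$ to $K$. By Proposition \ref{structure}, $K=GL_n$. By Schur's lemma, $\tau$ is a scalar.
\end{proof}

\appendix

\section{Computation of the bundle $\cA$}\label{app}

The element $\theta^\vee$ defines a grading $\g=\g_{-2}\oplus\g_{-1}\oplus\g_0\oplus\g_1\oplus\g_2$ with
$$\g_2=\C e,\qquad \g_{-2}=\C f,\qquad \dim\g_{\pm1}=2h-4,\qquad
[\g,e]=\C\theta^\vee\oplus\g_1\oplus\g_2 .$$
In particular $D-(2h-1)=2h-5+\dim\g_0$. This is zero for $\mathfrak{sl}_2$, and positive in all other cases, where $h\geq3$.

Give $z^k\g_j$ the degree $2k+j$. The elements $z^{-1}e$, $\theta^\vee$ and $zf$ have degree $0$, so our group $SL_2$ preserves each homogeneous part of $\g((z))$. Both $\g[[z]]$ and $\Lambda$ contain the parts of degree at least $1$, and both are zero in degrees below $-2$. The remaining parts are as follows.
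$$
\begin{array}{|c|c|c|c|}
\hline
\text{degree}&\Lambda&\g[[z]]&\text{quotient bundle on }SL_2/B\\
\hline
0&\C z^{-1}e\oplus\g_0\oplus\C zf&\g_0\oplus\C zf&\cO(2)\\
-1&z^{-1}\g_1\oplus\g_{-1}&\g_{-1}&\cO(1)^{2h-4}\\
-2&\C z^{-2}e\oplus\C z^{-1}\theta^\vee\oplus\C f&\C f&\cO(1)^2\\
\hline
\end{array}
$$
Each entry in the second column is an $SL_2$-module. So $\Lambda$ is stable under $SL_2$ and contains every $\Lambda_s$.

In degree $0$ the quotient is $\mathfrak{sl}_2/\mathrm{Lie}(B)$, which gives the tangent bundle of $\PP^1$. In degree $-1$ we get $2h-4$ copies of $(\C^2\otimes\cO)/\cO(-1)=\cO(1)$. In degree $-2$ we get $(\mathrm{Sym}^2\C^2\otimes\cO)/\cO(-2)=\cO(1)^2$. Hence $\cA=\cO(2)\oplus\cO(1)^{2h-2}$.

\end{document}
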